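\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\setlist[enumerate]{label=(\arabic*), itemsep=0.7ex}
\usepackage[hidelinks]{hyperref}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{ques}{Question}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb{R})}
\DeclareMathOperator{\tr}{tr}

\title{The spectrum of zero entropy subshifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Low complexity in a subshift is expected to make the spectrum of the associated Schr\"odinger operators small.
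Simon conjectured that this spectrum is Lebesgue null for every infinite minimal subshift.
This is false in general, and the standard positive criterion covers only a part of the class of nonsuperlinear complexity.
We prove the conjecture, for Schr\"odinger and for CMV operators, for all subshifts of zero entropy with countably many ergodic measures.
Among arbitrary minimal subshifts, we show that nonsuperlinear growth is the exact complexity threshold.
The main tool is an inequality that bounds the cancellation in products of transfer matrices by the entropy.
It also proves the conjecture of Bochi and Fayad that almost every pair formed by a hyperbolic and an elliptic matrix resists impurities.
\end{abstract}

\section{Introduction}

\subsubsection*{Spectra of subshifts}

A subshift with few words should be rigid in many ways.
One of the most studied instances of this principle comes from the theory of quasicrystals.
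Let $\cA\subseteq\R$ be finite and let $X\subseteq\cA^\Z$ be a subshift.
Each $x\in X$ defines a Schr\"odinger operator on $\ell^2(\Z)$,
\[
(H_x\psi)_n=\psi_{n+1}+\psi_{n-1}+x_n\psi_n,
\]
and we write $\Sigma(X)$ for the union of the spectra of these operators.
When $X$ is minimal, all the $H_x$ have spectrum $\Sigma(X)$, and this set has no isolated points.

For a periodic orbit or a full shift, $\Sigma(X)$ is a finite union of intervals.
In contrast, it is a Cantor set of Lebesgue measure zero for the Fibonacci subshift \cite{Su89}, for Sturmian subshifts \cite{BIST89}, and for aperiodic primitive substitutive and linearly recurrent subshifts \cite{Le02,LTWW02}.
Damanik and Lenz \cite{DL06} unified these results.
They proved that the spectrum of an infinite minimal subshift is null under Boshernitzan's condition (B), which asks that, for some invariant measure, some $c>0$ and infinitely many $n$, every word of length $n$ of $X$ have measure at least $c/n$.
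Simon \cite[Section 12.8]{Si05} conjectured, in the parallel setting of CMV operators, that the spectrum is null for every infinite minimal subshift.
Avila, Damanik and Zhang \cite{ADZ14} disproved this in both settings.
The following problem remained, where $p_X(n)$ is the number of words of length $n$ of $X$.

\begin{ques}\label{ques:main}
Which bounds on $p_X$ force $\Sigma(X)$ to have measure zero?
\end{ques}

Condition (B) implies unique ergodicity and $\liminf p_X(n)/n<+\infty$.
The last inequality defines the class (NSL) of nonsuperlinear complexity, whose minimal elements were characterized in $\cS$-adic terms by Espinoza \cite{Es23}.
Thus (B) reaches only a part of (NSL); it misses, for example, the interval exchanges that are not uniquely ergodic.
The multi-frequency potentials with null spectrum of \cite{CDFG22} are obtained from special codings that satisfy (B).
Above (NSL), the closest general result that we know is in \cite{ADZ14}: polynomial complexity together with a polynomial transitivity condition makes the density of states singular, which is weaker than having null spectrum.

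We show that, when there are few invariant measures, any subexponential bound is enough.

\begin{theo}\label{intro:zero}
Let $X\subseteq\cA^\Z$ be a subshift without periodic points, with zero entropy and with at most countably many ergodic measures.
\begin{enumerate}
\item If $\cA\subseteq\R$, then $\Sigma(X)$ has Lebesgue measure zero.
\item If $\cA$ is contained in the open unit disc and $X$ is minimal, then the spectrum of the extended CMV operators with Verblunsky coefficients in $X$ has Lebesgue measure zero.
\end{enumerate}
\end{theo}

In particular, Simon's conjecture is true for all uniquely ergodic subshifts of zero entropy.
It is also true for all minimal subshifts of finite topological rank, since these have zero entropy and finitely many ergodic measures (see \cite{DDMP21}).
Other examples, given in Section \ref{sec:apps}, are the nonconstant step functions sampled along a minimal translation of a torus or along the sequence $n^2\omega$, with no arithmetic condition on the irrational frequencies.

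If nothing is assumed about the measures, then the answer to Question \ref{ques:main} is precisely the class (NSL).

\begin{theo}\label{intro:threshold}
Let $\cA\subseteq\R$ be a finite set with at least two elements.
\begin{enumerate}
\item If $X\subseteq\cA^\Z$ is infinite and minimal and $\liminf p_X(n)/n<+\infty$, then $\Sigma(X)$ has measure zero.
\item If $g(n)/n\to+\infty$, then there is an infinite minimal $X\subseteq\cA^\Z$ such that $p_X(n)\le g(n)$ for all large $n$ and $\Sigma(X)$ has positive measure.
\end{enumerate}
\end{theo}

Item (2) is a refinement of the construction in \cite{ADZ14}.
It shows that the hypothesis on the measures cannot be dropped from Theorem \ref{intro:zero}.

Behind these results is a statement about products of matrices.
For a word $w$ and an energy $t\in\R$, let $A_w(t)$ be the transfer matrix of $w$, and let $L_\nu(t)$ be the Lyapunov exponent of an invariant measure $\nu$; the definitions are in Section \ref{sec:prelim}.
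At zero entropy, the norm turns out to be almost multiplicative.

\begin{theo}\label{intro:norms}
For every finite $\cA\subseteq\R$ there is a set $\cE\subseteq\R$ of Hausdorff dimension zero such that the following holds for every $t\notin\cE$ and every zero entropy subshift $X\subseteq\cA^\Z$.
\begin{enumerate}
\item For every $\varepsilon>0$ there is $c>0$ such that
\[
\|A_w(t)\|\ge c^m e^{-\varepsilon|w|}\,\|A_{v_1}(t)\|\cdots\|A_{v_m}(t)\|
\]
for every word $w$ of $X$ and every factorization $w=v_1\dots v_m$.
\item $t\in\Sigma(X)$ if and only if $L_\nu(t)=0$ for some ergodic measure $\nu$ of $X$.
\item If $X$ has a unique invariant measure $\nu$, then $\frac1n\log\|A_{x_{[0,n)}}(t)\|$ converges to $L_\nu(t)$ uniformly in $x\in X$.
\end{enumerate}
\end{theo}

Theorem \ref{theo:main} below is a version for arbitrary entropy.

The same method settles a problem on random-looking products of two matrices.
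A pair $(H,R)$ in $\SL$, with $H$ hyperbolic and $R$ elliptic, {\em resists impurities} if there are $\varepsilon,\gamma>0$ such that every product of $n$ factors from $\{H,R\}$, at most $\varepsilon n$ of which are equal to $R$, has norm at least $e^{\gamma n}$.
That almost every pair has this property is a conjecture originating in the work of Bochi and Fayad \cite{BF06}; see also \cite{BM15}.
Fayad and Krikorian \cite{FK08} proved exponential growth when $R$ appears at most $n^a$ times, with $a<1/2$.
The best result that we know, by Avila and Roblin \cite{AR09}, allows $o(n/(\log n\log\log n))$ appearances.
We denote by $R_t$ the rotation of angle $t$.

\begin{theo}\label{intro:impurities}
Let $H\in\SL$ have spectral radius $\Lambda>1$.
Every $t$ outside a set of Hausdorff dimension zero has the following property: for each $\lambda\in(1,\Lambda)$ there is $c>0$ such that any product of $n$ copies of $H$ and $m$ copies of $R_t$, in any order, has norm at least $\lambda^nc^m$.
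In particular, almost every hyperbolic-elliptic pair resists impurities.
\end{theo}

\subsubsection*{Strategy of the main proofs}

The entries of $A_w(t)$ are polynomials in $t$ with real zeros.
So $\|A_w(t)\|$ can be abnormally small only if many of these zeros are very close to $t$.
The only property of the zeros that we use is that their number in an interval is additive under concatenation of words, up to a bounded error.

A first attempt is to cut a word into halves, and to exclude by a union bound the energies at which the two halves cancel.
This loses a factor of order $p_X(n)$ for each block of length $n$.
The total loss per letter is then of order $\sum_k 2^{-k}\log p_X(2^k)$, and this series may diverge at zero entropy.
The difficulty is that the entropy is paid again at every scale.

We arrange to pay it only once.
We reveal the binary digits of $t$ in stages, and at each stage we put on the words a weight that rewards zeros near $t$ at all the scales already revealed.
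These weights do not depend on the next digits.
Hence, for most choices of those digits, the short words having a zero at the new scale carry very little weight.
Every word factors into such short words and into long blocks with no zero at the new scale, so the total weight at most doubles.
This factorization, which depends on the energy, takes the place of the desubstitution available in the $\cS$-adic setting.

Choosing a parameter digit by digit while controlling a family of dangerous configurations is a familiar device; see for instance \cite{PS10}.
The passage from uniform growth to null spectrum through Kotani's theorem follows \cite{Le02,DL06}, and our use of complex angles comes from \cite{He83,AB02}.

\subsubsection*{About the organization of the paper}

Section \ref{sec:prelim} collects the notation and the results that we quote.
The combinatorial estimate is proved in Section \ref{sec:counting} and is related to matrices in Section \ref{sec:zeros}.
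Theorems \ref{intro:zero} and \ref{intro:norms} are deduced in Section \ref{sec:main}.
Section \ref{sec:threshold} is devoted to Theorem \ref{intro:threshold}, and Section \ref{sec:apps} contains the examples and the proof of Theorem \ref{intro:impurities}.

\section{Preliminaries}\label{sec:prelim}

We write $\log^+y=\max(\log y,0)$, and $\cH^\alpha$ for the $\alpha$-dimensional Hausdorff measure on $\R$.
Matrices are given the Euclidean operator norm.

\subsection{Words and subshifts}

An {\em alphabet} $\cA$ is a finite set, and $\cA^*$ is the set of words over it, including the empty word.
A set $\cL\subseteq\cA^*$ is {\em factorial} if it contains all the factors of its elements.
A {\em subshift} is a nonempty closed set $X\subseteq\cA^\Z$ that is invariant under the shift.
Its language $\cL(X)$ is the factorial set of the words occurring in its points.
Its {\em entropy} is
\[
h(X)=\lim_{n\to+\infty}\tfrac1n\log p_X(n)=\inf_{n\ge1}\tfrac1n\log p_X(n).
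\]
For a finite set of words $\cW$, we write $\langle\cW\rangle$ and $|\cW|$ for the least and the greatest length of its elements, as in \cite{Es23}.

A sequence of words $(w_j)_j$ with $|w_j|\to+\infty$ {\em equidistributes} for an invariant probability measure $\nu$ if the frequency in $w_j$ of each word $u$ tends to the $\nu$-measure of the cylinder of $u$.
By compactness, any sequence in $\cL(X)$ whose lengths diverge has a subsequence that equidistributes for some invariant measure of $X$.

\subsection{Families of matrices}

Given matrices $A_a(t)\in\SL$, for $a\in\cA$, and a word $w=a_1\dots a_n$, we set $A_w(t)=A_{a_n}(t)\cdots A_{a_1}(t)$.
Two kinds of families will be considered.
The {\em Schr\"odinger family} of an alphabet $\cA\subseteq\R$ is
\[
A_a(t)=\begin{pmatrix}t-a&-1\\1&0\end{pmatrix},\qquad t\in\R.
\]
A {\em rotation family} is one of the form $A_a(t)=B_aR_t$, with $t\in(0,\pi)$ and fixed $B_a\in\SL$.

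When $\cA$ lies in the open unit disc, the Szeg\H{o} transfer matrix of $a\in\cA$ at the point $e^{2it}$ is, up to the scalar $e^{it}$,
\[
(1-|a|^2)^{-1/2}\begin{pmatrix}1&-\bar a\\-a&1\end{pmatrix}\begin{pmatrix}e^{it}&0\\0&e^{-it}\end{pmatrix}.
\]
A fixed unitary conjugation maps $\mathrm{SU}(1,1)$ onto $\SL$ and the last factor to $R_t$.
It turns these matrices into a rotation family, which we call the {\em Szeg\H{o} family}.

The {\em Lyapunov exponent} of an invariant measure $\nu$ is
\[
L_\nu(t)=\lim_{n\to+\infty}\frac1n\int\log\|A_{x_{[0,n)}}(t)\|\,d\nu(x)\ge0.
\]
By bounded convergence, it is the average of the exponents of the ergodic components of $\nu$.
A family is {\em uniformly hyperbolic} over $X$ at $t$ if there are $c,\gamma>0$ such that $\|A_w(t)\|\ge ce^{\gamma|w|}$ for all $w\in\cL(X)$.

\subsection{Two theorems from spectral theory}

The first result is due to Johnson \cite{Jo86}.
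For the forms stated here, see \cite{Zh20} and \cite{DFLY16}.

\begin{theo}\label{theo:johnson}
Let $X\subseteq\cA^\Z$ be a subshift.
If $\cA\subseteq\R$, then $t\in\Sigma(X)$ if and only if the Schr\"odinger family is not uniformly hyperbolic over $X$ at $t$.
If $\cA$ lies in the open unit disc and $X$ is minimal, then $e^{2it}$ is in the spectrum of the extended CMV operators of $X$ if and only if the Szeg\H{o} family is not uniformly hyperbolic over $X$ at $t$.
\end{theo}

The second is due to Kotani \cite{Ko89}.
Its CMV version is in \cite[Section 10.11]{Si05}.

\begin{theo}\label{theo:kotani}
Let $\nu$ be an ergodic measure on $\cA^\Z$ that is not carried by a periodic orbit.
For the Schr\"odinger and Szeg\H{o} families, the set $\{t:L_\nu(t)=0\}$ has Lebesgue measure zero.
\end{theo}

\section{Counting systems}\label{sec:counting}

This section contains the core of the paper, and no matrices appear in it.

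\begin{defi}
Let $\kappa\ge1$.
A {\em $\kappa$-counting system} is a family $(N_w)_{w\in\cA^*}$ of measures on $\R$, each of which is a finite sum of unit Dirac masses, such that for all words $u,v$ and every interval $I$:
\begin{enumerate}[label=$(\mathcal{N}_{\arabic*})$]
\item $N_u(\R)\le\kappa|u|$.
\item $|N_{uv}(I)-N_u(I)-N_v(I)|\le\kappa$.
\end{enumerate}
\end{defi}

We measure how close the atoms of $N_w$ are to a point $t$ by
\[
U_r(w,t)=\int\log^+\frac{r}{|t-y|}\,dN_w(y)\in[0,+\infty].
\]
A {\em cost} is a map $\varphi\colon\cA^*\to\R$ that is positive on letters and satisfies $\varphi(uv)=\varphi(u)+\varphi(v)$.

\begin{prop}\label{prop:counting}
Let $(N_w)$ be a $\kappa$-counting system, $\cL$ a nonempty factorial set, and $\varphi$ a cost such that $\sum_{w\in\cL}e^{-\varphi(w)}<+\infty$.
Let $\alpha\in(0,1]$.
Then, for $\cH^\alpha$-almost every $t\in\R$, there is $r\in(0,1]$ such that
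\begin{equation}\label{eq:counting}
U_r(w,t)\le500\,\kappa\alpha^{-2}\varphi(w)\quad\text{for all }w\in\cL.
\end{equation}
\end{prop}

The data of the proposition stay fixed until the end of the section.

\subsection{Construction of the weights}

Let $K=\sum_{w\in\cL}e^{-\varphi(w)}$ and $Q=\lceil3/\alpha\rceil$, so that $3\le Q\le4/\alpha$.
For $k\ge1$, we put
\[
r_k=2^{-Q^k},\qquad a_k=\frac{\alpha Q^k}{30\kappa},\qquad T_k=\lceil e^{a_k}\rceil,\qquad\delta_k=6\kappa a_ke^{-a_k}.
\]
Let $\cD_k$ be the partition of $\R$ into the intervals $[jr_k,(j+1)r_k)$, $j\in\Z$.
For $I\in\cD_k$, the union of $I$ and its two neighbors in $\cD_k$ is denoted by $I^*$.

We choose an initial level $k_0$.
All that is required of it is
\begin{equation}\label{eq:k0}
e^{a_{k_0}}\ge4,\qquad\sum_{k>k_0}\delta_k\le\min_{a\in\cA}\varphi(a),\qquad2^{k-k_0}K\le e^{a_k/2}\ \text{ for all }k\ge k_0,
\end{equation}
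and every large enough $k_0$ satisfies these conditions.

Let $k\ge k_0$ and $I\in\cD_k$.
For $j\le k$, let $I_j$ be the element of $\cD_j$ that contains $I$.
We define
\[
\Phi_I(w)=\sum_{k_0<j\le k}a_jN_w(I_j^*),\qquad
q_I(w)=\exp\Big(\Phi_I(w)-\varphi(w)-|w|\sum_{k_0<j\le k}\delta_j\Big).
\]
Since $\sum_{j\le k}a_j\le2a_k$, Condition $(\mathcal{N}_2)$ gives
\begin{equation}\label{eq:subadd}
\Phi_I(uv)\le\Phi_I(u)+\Phi_I(v)+2\kappa a_k.
\end{equation}
We say that $I$ is {\em good} if
\[
\sum_{w\in\cL}q_I(w)\le2^{k-k_0}K.
\]
All the elements of $\cD_{k_0}$ are good.

\subsection{Basic properties of the weights}

\begin{lem}\label{lem:step}
Let $k>k_0$ and let $I\in\cD_{k-1}$ be good.
Then at most $24\kappa e^{6\kappa a_k}$ of the intervals $J\in\cD_k$ contained in $I$ fail to be good.
\end{lem}

\begin{proof}
We abbreviate $a=a_k$, $T=T_k$, $\delta=\delta_k$ and $Z=\sum_{w\in\cL}q_I(w)$.
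By \eqref{eq:k0}, $Z\le e^{a/2}$.

For $J\in\cD_k$ contained in $I$, call a word $v\in\cL$ {\em $J$-resonant} if $|v|\le T$ and $N_v(J^*)>0$.
Let $Z(J)$ be the sum of $q_I(v)$ over the $J$-resonant words.
A word of length at most $T$ has at most $\kappa T$ atoms, and each of them lies in $J^*$ for at most three intervals $J$.
As $q_I$ does not depend on $J$, we get
\[
\sum_JZ(J)\le3\kappa TZ\le6\kappa e^{2a}.
\]
Hence, all the intervals $J$ but at most $24\kappa e^{(4\kappa+2)a}\le24\kappa e^{6\kappa a}$ satisfy
\begin{equation}\label{eq:light}
e^{4\kappa a}Z(J)\le1/4.
\end{equation}
We show that \eqref{eq:light} implies that $J$ is good.
\medskip

Call {\em piece} an element of $\cL$ that is $J$-resonant or has length $T$.
Given $w\in\cL$, remove its shortest prefix that is a piece, and repeat this for as long as possible.
We obtain a factorization
\[
w=v_1\dots v_m\,u,\qquad m\ge0,
\]
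in which the $v_i$ are pieces and no prefix of $u\in\cL$ is a piece.
In particular, $|u|<T$ and $N_u(J^*)=0$.
If $v_i=v'b$, with $b$ a letter, then $N_{v'}(J^*)=0$ because $v_i$ was chosen as short as possible.
So $(\mathcal{N}_1)$ and $(\mathcal{N}_2)$ give $N_{v_i}(J^*)\le2\kappa$.
Therefore, $\Phi_J(u)=\Phi_I(u)$ and $\Phi_J(v_i)\le\Phi_I(v_i)+2\kappa a$.
Applying \eqref{eq:subadd} to $J$ at each of the $m$ cuts, we find
\[
\Phi_J(w)\le\Phi_I(u)+\sum_{i=1}^m\big(\Phi_I(v_i)+4\kappa a\big).
\]
Since $\varphi$ and the length are additive, it follows that
\begin{equation}\label{eq:product}
q_J(w)\le q_I(u)\prod_{i=1}^me^{4\kappa a-\delta|v_i|}q_I(v_i).
\end{equation}

We now sum $e^{4\kappa a-\delta|v|}q_I(v)$ over all the pieces $v$.
The resonant ones contribute at most $1/4$ by \eqref{eq:light}.
As $\delta T\ge6\kappa a$, those of length $T$ contribute at most
\[
e^{4\kappa a-\delta T}Z\le e^{-2\kappa a+a/2}\le e^{-a}\le1/4.
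\]
The word $w$ is determined by $(v_1,\dots,v_m,u)$, so \eqref{eq:product} yields
\[
\sum_{w\in\cL}q_J(w)\le Z\sum_{m\ge0}2^{-m}=2Z\le2^{k-k_0}K.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:goodpoint}
Let $t\in\R$.
If the interval $I_k\in\cD_k$ containing $t$ is good for every $k\ge k_0$, then \eqref{eq:counting} holds with $r=r_{k_0+1}$.
\end{lem}

\begin{proof}
Fix $w\in\cL$ and write $\Phi_k=\Phi_{I_k}(w)$.
We claim that $\Phi_k\le4\varphi(w)$ for all $k\ge k_0$.
This is clear for $k=k_0$.
For $k>k_0$, the interval $I_k$ is good, so $q_{I_k}(w)\le e^{a_k/2}$ by \eqref{eq:k0}.
Using \eqref{eq:k0} once more,
\[
\Phi_k\le2\varphi(w)+a_k/2.
\]
If $N_w(I_k^*)\ge1$, then $a_k\le\Phi_k$, and the last inequality gives $\Phi_k\le4\varphi(w)$.
Otherwise $N_w(I_k^*)=0$ and $\Phi_k=\Phi_{k-1}$.
The claim follows by induction, and thus
\begin{equation}\label{eq:total}
\sum_{j>k_0}a_jN_w(I_j^*)\le4\varphi(w).
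\end{equation}
In particular, $N_w$ has no atom at $t$.
An atom $y$ with $|t-y|<r$ satisfies $r_{j+1}\le|t-y|<r_j$ for some $j>k_0$.
It then belongs to $I_j^*$, and its contribution to $U_r(w,t)$ is at most
\[
\log(1/r_{j+1})\le Q^{j+1}\le120\,\kappa\alpha^{-2}a_j.
\]
We conclude by \eqref{eq:total}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:counting}}

\begin{proof}[Proof of Proposition \ref{prop:counting}]
Let $M\ge1$, and let $F$ be the set of the $t\in[-M,M]$ for which \eqref{eq:counting} fails for every $r\in(0,1]$.
By Lemma \ref{lem:goodpoint}, each $t\in F$ lies, for some $k>k_0$, in an interval of $\cD_k$ that is not good and is contained in a good interval of $\cD_{k-1}$.
By Lemma \ref{lem:step}, the number of such intervals of $\cD_k$ that meet $[-M,M]$ is at most
\[
(2M+2)\,r_{k-1}^{-1}\cdot24\kappa e^{6\kappa a_k}.
\]
Here $r_{k-1}^{-1}=r_k^{-1/Q}\le r_k^{-\alpha/3}$ and $e^{6\kappa a_k}=e^{\alpha Q^k/5}\le r_k^{-\alpha/3}$.
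So $F$ is covered by intervals of length at most $r_{k_0}$ whose lengths, raised to the power $\alpha$, have sum at most
\[
24\kappa(2M+2)\sum_{k>k_0}r_k^{\alpha/3}.
\]
The set $F$ does not depend on $k_0$, and this bound tends to $0$ as $k_0\to+\infty$.
Therefore $\cH^\alpha(F)=0$.
\end{proof}

\section{From zeros to norms}\label{sec:zeros}

We now attach a counting system to a family of matrices.
The next proposition says that $U_r$ is the only obstruction to the additivity of $\log\|A_w(t)\|$.

\begin{prop}\label{prop:zeros}
For any Schr\"odinger or rotation family, there is a $5$-counting system $(N_w)$ with the following property.
For every parameter $t$ and every $r\in(0,1]$, there are $G\colon\cA^*\to\R$ and $D\ge0$ such that, for all words $u,v,w$:
\begin{enumerate}
\item $|G(uv)-G(u)-G(v)|\le D$.
\item $G(w)-U_r(w,t)-D\le\log\|A_w(t)\|\le G(w)+D$.
\end{enumerate}
\end{prop}

We will use the following consequence of summation by parts.
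If $\mu$ is a finitely supported signed measure on a compact interval, $|\mu(I)|\le\kappa$ for every subinterval $I$, and $g$ has bounded variation, then
\begin{equation}\label{eq:parts}
\Big|\int g\,d\mu\Big|\le\kappa\big(\sup|g|+\operatorname{Var}g\big).
\end{equation}

\subsection{Zeros of rotation families}

In view of Theorem \ref{intro:impurities}, the next lemma also allows letters that do not rotate.

\begin{lem}\label{lem:rotation}
Let $A_a(t)=B_aR_{d_at}$, where $B_a\in\SL$ and $d_a\in\{0,1\}$, and let $d(w)$ be the sum of the $d_a$ over the letters of $w$.
Let $e,e'\in\R^2$ be unit vectors.
For every word $w$, there are a real number $\gamma_w$ and $d(w)$ points $y_j\in[0,\pi)$ such that
\begin{equation}\label{eq:sines}
\langle A_w(t)e,e'\rangle=\gamma_w\prod_{j=1}^{d(w)}2\sin(t-y_j).
\end{equation}
The measures $N_w^{e,e'}=\sum_j\delta_{y_j}$ form a $5$-counting system.
Changing $e$ and $e'$ changes $N_w^{e,e'}(I)$ by at most $4$, for any interval $I$.
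\end{lem}

\begin{proof}
We identify the projective line with $\R/\pi\Z$ and lift the action of each $B_a$ to an increasing homeomorphism of $\R$ commuting with the translation by $\pi$.
The rotation $R_t$ is lifted to the translation by $t$.
By composition, we get lifts $\tilde A_w(t)$.
Let $\xi$ be the angle of $e$ and put $\rho_w^e(t)=\tilde A_w(t)(\xi)-\xi$.

If $d(w)=0$, then $\rho_w^e$ is constant and \eqref{eq:sines} is trivial.
If $d(w)\ge1$, then $\rho_w^e$ is continuous and strictly increasing, and $\rho_w^e(t+\pi)=\rho_w^e(t)+d(w)\pi$.
Hence $A_w(t)e$ is orthogonal to $e'$ for exactly $d(w)$ values $y_j\in[0,\pi)$.
The left side of \eqref{eq:sines} is a homogeneous polynomial of degree $d(w)$ in $\cos t$ and $\sin t$, so it factors as stated.
In both cases, for an interval $I\subseteq[0,\pi)$ with endpoints $s\le s'$,
\begin{equation}\label{eq:winding}
\Big|N_w^{e,e'}(I)-\frac{\rho_w^e(s')-\rho_w^e(s)}{\pi}\Big|\le1.
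\end{equation}

If $f$ is increasing and commutes with the translation by $\pi$, then $f(\xi)-\xi$ oscillates by at most $\pi$.
Thus $|\rho^e_{uv}-\rho^e_u-\rho^e_v|\le\pi$, and changing $e$ changes $\rho_w^e$ by at most $\pi$.
Together with \eqref{eq:winding}, the first bound gives $(\mathcal{N}_2)$ with $\kappa=3+2$, and the second gives the last assertion.
Condition $(\mathcal{N}_1)$ is clear.
\end{proof}

\subsection{Proof of Proposition \ref{prop:zeros}}

\begin{proof}[Proof of Proposition \ref{prop:zeros}]
Throughout the proof, $O(1)$ denotes a quantity bounded independently of the words.

We begin with the Schr\"odinger family.
Let $H_w$ be the tridiagonal matrix with diagonal $w$ and with ones next to the diagonal.
Let $N_w$ count its eigenvalues, which lie in a compact interval independent of $w$.
The matrices $H_{uv}$ and $H_u\oplus H_v$ differ by a matrix with at most one positive and one negative eigenvalue.
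By the min-max principle, their numbers of eigenvalues in a half-line differ by at most $1$.
So $(N_w)$ is a $2$-counting system, and hence a $5$-counting system.
We define
\[
G(w)=\int\log\max(|t-y|,r)\,dN_w(y).
\]
Item (1) follows from \eqref{eq:parts}.
The polynomial $P_w(t)=\det(t-H_w)$ satisfies
\[
\log|P_w(t)|=G(w)-U_r(w,t)\le G(w).
\]
The upper left entry of $A_w(t)$ is $P_w(t)$, and this gives the lower bound in Item (2).
For $|w|\ge2$, the other entries are $\pm P_{w'}(t)$, where $w'$ is obtained by deleting the first letter of $w$, the last one, or both.
Since $G(w')=G(w)+O(1)$ by Item (1), the upper bound follows.
\medskip

Consider now a rotation family.
We apply Lemma \ref{lem:rotation} with all $d_a=1$, and first compute $\gamma_w$ for $w=a_1\dots a_n$.
Let $\zeta=(1,i)^{\mathsf T}/\sqrt2$.
When $z$ is complex and $\operatorname{Im}z\to+\infty$, we have $e^{iz}R_z\to\zeta\zeta^*$ and $|2e^{iz}\sin(z-y)|\to1$.
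The identity \eqref{eq:sines} extends to complex angles, so
\[
|\gamma_w|=|e'^{\,\mathsf T}B_{a_n}\zeta|\cdot\prod_{j<n}|\zeta^*B_{a_j}\zeta|\cdot|\zeta^*e|.
\]
The first and last factors are $\|B_{a_n}^{\mathsf T}e'\|/\sqrt2$ and $1/\sqrt2$.
Also, $4|\zeta^*B\zeta|^2=\tr(B^{\mathsf T}B)+2>0$ for $B\in\SL$.
Therefore $\log|\gamma_w|=c(w)+O(1)$, where $c(w)=\sum_{j\le n}\log|\zeta^*B_{a_j}\zeta|$ is additive.

Let $e_1,e_2$ be the standard basis and $N_w=N_w^{e_1,e_1}$.
As $t\in(0,\pi)$, the function
\[
g(y)=\log|2\sin(t-y)|+\log^+\frac r{|t-y|}
\]
extends continuously to $y=t$ and has bounded variation on $[0,\pi]$.
We define $G(w)=c(w)+\int g\,dN_w$.
Item (1) follows again from \eqref{eq:parts}.
By \eqref{eq:sines},
\[
\log|\langle A_w(t)e_1,e_1\rangle|=G(w)-U_r(w,t)+O(1),
\]
which gives the lower bound in Item (2).
Finally, for $e,e'\in\{e_1,e_2\}$, the last assertion of Lemma \ref{lem:rotation} and \eqref{eq:parts} yield
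\[
\log|\langle A_w(t)e,e'\rangle|\le c(w)+\int g\,dN_w^{e,e'}+O(1)\le G(w)+O(1).\qedhere
\]
\end{proof}

\section{Main Theorems}\label{sec:main}

\subsection{The entropy inequality}

The following theorem holds for subshifts of any entropy.
Its exceptional set depends only on the family of matrices.

\begin{theo}\label{theo:main}
Consider a Schr\"odinger or rotation family over $\cA$.
Let $\alpha\in(0,1]$ and $C=2500\,\alpha^{-2}$.
There is a set $\cE_\alpha$ with $\cH^\alpha(\cE_\alpha)=0$ such that, for every parameter $t\notin\cE_\alpha$ and every subshift $X\subseteq\cA^\Z$:
\begin{enumerate}
\item For every $\beta>Ch(X)$ there is $D'$ such that, if $w=v_1\dots v_m\in\cL(X)$, then
\[
\log\|A_w(t)\|\ge\sum_{i=1}^m\log\|A_{v_i}(t)\|-D'm-\beta|w|.
\]
\item If $(w_j)_j$ is a sequence in $\cL(X)$ that equidistributes for $\nu$, then all the limit points of $|w_j|^{-1}\log\|A_{w_j}(t)\|$ lie in $[L_\nu(t)-Ch(X),L_\nu(t)]$.
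\item If the family is not uniformly hyperbolic over $X$ at $t$, then $L_\nu(t)\le Ch(X)$ for some ergodic measure $\nu$ of $X$.
\end{enumerate}
\end{theo}

\begin{proof}
Let $(N_w)$ be given by Proposition \ref{prop:zeros}.
For $\ell\ge1$ and a nonempty $F\subseteq\cA^\ell$, let $\cL_F$ be the factorial set of the words whose factors of length $\ell$ all belong to $F$.
It has at most $(\#F)^{n/\ell}(\#\cA)^\ell$ elements of length $n$.
So, if $\eta>\ell^{-1}\log\#F$, Proposition \ref{prop:counting} applies to $\cL_F$ and the cost $\varphi(w)=\eta|w|$.
We let $\cE_\alpha$ be the union of the exceptional sets over the countably many pairs $(F,\eta)$ with $\eta$ rational.

Let $t\notin\cE_\alpha$ and $\beta>Ch(X)$.
Choose $\ell$ and a rational $\eta$ with $\ell^{-1}\log p_X(\ell)<\eta<\beta/C$, and take $F=\cL(X)\cap\cA^\ell$.
Since $\cL(X)\subseteq\cL_F$, there is $r$ such that $U_r(w,t)\le\beta|w|$ for all $w\in\cL(X)$.
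With $G$ and $D$ as in Proposition \ref{prop:zeros},
\begin{align*}
\log\|A_w(t)\|&\ge G(w)-\beta|w|-D\ge\sum_{i=1}^mG(v_i)-Dm-\beta|w|\\
&\ge\sum_{i=1}^m\log\|A_{v_i}(t)\|-2Dm-\beta|w|.
\end{align*}
This proves Item (1).
\medskip

For Item (2), fix $\ell\ge1$ and let $w\in\cL(X)$ have length $n\ge\ell$.
There are $\ell$ ways of cutting $w$ into consecutive blocks of length $\ell$ and two shorter end blocks.
We apply Item (1) to each of them and take the average.
As norms in $\SL$ are at least $1$, we obtain
\[
\log\|A_w(t)\|\ge\frac1\ell\sum_{0\le i\le n-\ell}\log\|A_{w_{[i,i+\ell)}}(t)\|-D'\Big(\frac n\ell+2\Big)-\beta n.
\]
Let $L_\nu^{(\ell)}=\ell^{-1}\int\log\|A_{x_{[0,\ell)}}(t)\|\,d\nu(x)$.
The last inequality shows that the limit points in Item (2) are at least $L_\nu^{(\ell)}-D'/\ell-\beta$.
The same averaging, with the submultiplicativity of the norm in place of Item (1), shows that they are at most $L_\nu^{(\ell)}$.
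We let $\ell\to+\infty$ and then $\beta\to Ch(X)$.
\medskip

Under the hypothesis of Item (3), for each $j\ge2$ there is $w_j\in\cL(X)$ with $\|A_{w_j}(t)\|<j^{-1}e^{|w_j|/j}$.
Then $|w_j|\to+\infty$ and $|w_j|^{-1}\log\|A_{w_j}(t)\|\to0$.
A subsequence equidistributes for an invariant measure $\nu$ of $X$, and Item (2) gives $L_\nu(t)\le Ch(X)$.
Some ergodic component of $\nu$ satisfies the same inequality.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{intro:norms}]
The set $\cE=\bigcap_{j\ge1}\cE_{1/j}$ has Hausdorff dimension zero.
If $t\notin\cE$, then Theorem \ref{theo:main} applies to $t$ for some $\alpha$, and $Ch(X)=0$.
Item (1) is then Item (1) of that theorem.

If $t\in\Sigma(X)$, then Theorem \ref{theo:johnson} and Item (3) of Theorem \ref{theo:main} give an ergodic $\nu$ with $L_\nu(t)=0$.
Conversely, a vanishing exponent rules out uniform hyperbolicity, so it implies $t\in\Sigma(X)$.
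This proves Item (2).

If $X$ is uniquely ergodic, then every sequence in $\cL(X)$ whose lengths diverge equidistributes for its measure.
So Item (3) follows from Item (2) of Theorem \ref{theo:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:zero}]
We use Theorem \ref{theo:main} with $\alpha=1$, for the Schr\"odinger family in Item (1) and for the Szeg\H{o} family in Item (2).
By Theorem \ref{theo:johnson}, the parameters corresponding to the spectrum belong to
\[
\cE_1\cup\bigcup_{\nu\text{ ergodic}}\{t:L_\nu(t)=0\}.
\]
In the CMV case the parametrization leaves out only the point $1$ of the circle.
The union is countable by hypothesis.
As $X$ has no periodic points, each of its terms is Lebesgue null by Theorem \ref{theo:kotani}.
\end{proof}

For a uniquely ergodic $X\subseteq\cA^\Z$ of positive entropy, with $\cA\subseteq\R$, the same argument shows that $L_\nu(t)\le2500\,h(X)$ for almost every $t\in\Sigma(X)$.
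We have not been able to decide the following.

\begin{ques}
Is there an infinite, minimal and uniquely ergodic subshift, necessarily of positive entropy, whose spectrum has positive measure?
\end{ques}

\section{The complexity threshold}\label{sec:threshold}

In this section we prove Theorem \ref{intro:threshold}.
For Item (1), note that $\liminf p_X(n)/n<+\infty$ implies $h(X)=0$.
Moreover, a minimal subshift satisfying this condition has finitely many ergodic measures, by a theorem of Boshernitzan \cite{Bo85}.
Thus Theorem \ref{intro:zero} applies.

For Item (2), we follow the idea of \cite{ADZ14} of appending long powers of a word in order to keep its transfer matrix elliptic.
We need to know that the number of exponents used can be fixed before their size.
For a nonempty word $w$, let $\Omega(w)=\{t\in\R:|\tr A_w(t)|<2\}$.

\begin{lem}\label{lem:powers}
Let $u,w$ be nonempty words and $\varepsilon>0$.
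There is $m\ge1$ such that, for every $s_0\ge1$, the set $\Omega(w)\setminus\bigcup_{s_0\le s<s_0+m}\Omega(uw^s)$ has measure at most $\varepsilon$.
\end{lem}

\begin{proof}
For $t\in\Omega(w)$, the matrix $A_w(t)$ is conjugate to a rotation $R_\theta$.
Since $\tr A_w$ is a nonconstant polynomial, $\Omega(w)$ is bounded and $\theta/\pi$ is irrational for all but countably many $t$.
For such $t$, we have $\tr A_{uw^s}(t)=\rho\cos(s\theta+\psi)$, with $\rho$ and $\psi$ independent of $s$.
By the minimality of irrational rotations, the integers $s$ for which this number lies in $(-2,2)$ have bounded gaps.
Let $\Omega_m$ be the Borel set of the $t\in\Omega(w)$ such that any $m$ consecutive positive integers contain such an $s$.
These sets increase to a subset of full measure of $\Omega(w)$, so any large $m$ works.
\end{proof}

\begin{proof}[Proof of Item (2) of Theorem \ref{intro:threshold}]
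Let $\cW_0=\{a,b\}$ consist of two distinct letters.
Suppose that $\cW_k$ is defined, and let $u_k$ be the concatenation of all its elements.
We set
\[
\cW_{k+1}=\{u_kw^s:w\in\cW_k,\ s_k\le s<s_k+m_k\},\qquad\Omega_k=\bigcup_{w\in\cW_k}\Omega(w).
\]
The integer $m_k$ is chosen first, using Lemma \ref{lem:powers}, so that $\Omega_k\setminus\Omega_{k+1}$ has measure at most $2^{-k-1}$ whatever $s_k$ is.
The integer $s_k\ge2^{k+3}|u_k|$ will be specified below.

Let $X$ be the set of the sequences all of whose factors occur in some word of $\bigcup_k\cW_k$.
Each word of $\cW_k$ occurs in every word of $\cW_{k+1}$, and the words of the later levels are concatenations of words of $\cW_{k+1}$.
Hence $X$ is minimal and $\cW_k\subseteq\cL(X)$ for all $k$.
For $w\in\cW_k$ and $s\ge s_k$, the frequencies of $a$ in $w$ and in $u_kw^s$ differ by at most $2^{-k-3}$.
So $X$ has arbitrarily long words in which this frequency is at least $3/4$, and others in which it is at most $1/4$.
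In particular, $X$ is not a periodic orbit.
\medskip

We now bound the complexity.
Let $n_k=s_k\langle\cW_k\rangle$ and suppose that $n_k\le n<n_{k+1}$.
In a concatenation of words of $\cW_{k+2}$, the prefixes $u_{k+1}$ are separated by powers of length greater than $n$.
Thus every word of length $n$ of $X$ occurs in a sequence $\dots ww\,u_{k+1}\,w'w'\dots$ with $w,w'\in\cW_{k+1}$, and so
\[
p_X(n)\le(\#\cW_{k+1})^2\big(n+|u_{k+1}|+2|\cW_{k+1}|\big).
\]
We have $\#\cW_{k+1}\le m_k\#\cW_k$ and $|u_{k+1}|\le\#\cW_{k+1}\cdot|\cW_{k+1}|$.
Also, as $s_k\le n$,
\[
|\cW_{k+1}|\le\big(|u_k|+(1+m_k)|\cW_k|\big)\,n.
\]
Therefore $p_X(n)\le C_kn$, where $C_k$ depends only on $\cW_k$ and $m_k$.
We choose $s_k$ so that $g(n)\ge C_kn$ for all $n\ge s_k$.
Then $p_X(n)\le g(n)$ for all $n\ge n_0$.
\medskip

It remains to estimate the spectrum.
As $\Omega_0$ contains $(a-2,a+2)$, the set $\bigcap_k\Omega_k$ has measure at least $3$.
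Let $t$ belong to it, and for each $k$ pick $w_k\in\cW_k$ with $t\in\Omega(w_k)$.
The word $w_k^{s_k}$ is in $\cL(X)$.
By the Cayley--Hamilton theorem, a matrix $A\in\SL$ with $|\tr A|<2$ satisfies $\|A^s\|\le2s\|A\|$.
Since $\log\|A_{w_k}(t)\|=O(|w_k|)$ and $s_k\to+\infty$, we get
\[
\frac{1}{s_k|w_k|}\log\|A_{w_k}(t)^{s_k}\|\longrightarrow0.
\]
So the family is not uniformly hyperbolic over $X$ at $t$, and $t\in\Sigma(X)$ by Theorem \ref{theo:johnson}.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Codings of zero entropy systems}

\begin{coro}\label{coro:codings}
Let $T$ be a uniquely ergodic homeomorphism of a compact metric space $Y$, with zero entropy and invariant measure $\mu$.
Let $f\colon Y\to\R$ take finitely many values and be continuous at $\mu$-almost every point.
Suppose that the sequence $x(y)=(f(T^ny))_{n\in\Z}$ is not almost surely periodic.
Then the spectrum of $H_{x(y)}$ has Lebesgue measure zero for every $y\in Y$.
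\end{coro}

\begin{proof}
Let $X$ be the closure of $\{x(y):y\in Y\}$, and let $\nu$ be the image of $\mu$ in $X$.
For each word $u$, the indicator function of $\{y:x(y)_{[0,|u|)}=u\}$ is continuous $\mu$-almost everywhere.
By unique ergodicity, its Birkhoff averages converge uniformly on $Y$ to its integral.
Every word of $X$ occurs in some $x(y)$, so $\nu$ is the only invariant measure of $X$.
As $\nu$ is a factor of $\mu$, the variational principle gives $h(X)=0$.
A periodic point of $X$ would force $\nu$ to be carried by its orbit, against the hypothesis.
We conclude by Theorem \ref{intro:zero}.
\end{proof}

The corollary applies to every minimal translation of a torus, of any dimension, and every function $f$ that is constant on the cells of a finite partition into polytopes and is not almost everywhere constant.
Indeed, such a translation is totally ergodic, so the sequence $x(y)$ is not almost surely periodic.
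The same holds for the skew shift $(y_1,y_2)\mapsto(y_1+2\omega,y_2+y_1)$ with $\omega$ irrational.
For example, the potential $x_n=\lambda\mathbf 1_{[0,1/2)}(n^2\omega\bmod1)$ has null spectrum for every irrational $\omega$ and every $\lambda\ne0$.

\subsection{The conjecture of Bochi and Fayad}

\begin{proof}[Proof of Theorem \ref{intro:impurities}]
Since $R_{t+\pi}=-R_t$, it is enough to consider $t\in(0,\pi)$.
We use Lemma \ref{lem:rotation} with $\cA=\{0,1\}$, $A_0(t)=H$ and $A_1(t)=R_t$.
We take for $e=e'$ a unit eigenvector of $H$ whose eigenvalue has modulus $\Lambda$, and write $N_w=N_w^{e,e}$.

Let $w$ have $n$ zeros and $m$ ones.
Evaluating \eqref{eq:sines} at $t=0$ gives $\Lambda^n\le2^m|\gamma_w|$.
For each $t\in(0,\pi)$ there is $c_t>0$ such that $|\sin(t-y)|\ge c_t|t-y|$ for all $y\in[0,\pi]$.
Hence \eqref{eq:sines} implies that, for every $r\in(0,1]$,
\begin{equation}\label{eq:impure}
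\|A_w(t)\|\ge\Lambda^n\prod_{j=1}^m|\sin(t-y_j)|\ge\Lambda^n(c_tr)^me^{-U_r(w,t)}.
\end{equation}

Fix $\alpha\in(0,1]$ and let $C=2500\,\alpha^{-2}$.
For each rational $\eta>0$, choose $b_\eta$ with $e^{-\eta}+e^{-b_\eta}<1$.
The cost defined by $\varphi(0)=\eta$ and $\varphi(1)=b_\eta$ satisfies $\sum_{w\in\cA^*}e^{-\varphi(w)}<+\infty$.
By Proposition \ref{prop:counting}, $\cH^\alpha$-almost every $t$ has the property that, for each rational $\eta>0$, there is $r$ with $U_r(w,t)\le C(\eta n+b_\eta m)$ for all $w$.
Then \eqref{eq:impure} gives
\[
\|A_w(t)\|\ge\big(\Lambda e^{-C\eta}\big)^n\big(c_tre^{-Cb_\eta}\big)^m.
\]
Given $\lambda<\Lambda$, we take $\eta$ with $\Lambda e^{-C\eta}\ge\lambda$ and obtain the desired inequality.
The set of the $t$ for which the property in the theorem fails is thus $\cH^\alpha$-null for every $\alpha$, and so it has dimension zero.
\medskip

If $t$ has this property, we may assume $c\le1$ and choose $\varepsilon>0$ with $\lambda^{1-\varepsilon}c^\varepsilon>1$.
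This shows that $(H,R_t)$ resists impurities.
Resisting impurities is a Borel condition.
It is invariant under simultaneous conjugation: conjugating changes the norms by a bounded factor, and after decreasing $\varepsilon$ all the short admissible products are powers of $H$.
Finally, the elliptic matrices are smoothly parametrized as $BR_tB^{-1}$ by their fixed point in the hyperbolic plane and their angle $t$.
For each $H$ and each $B$, the pair $(B^{-1}HB,R_t)$ resists impurities for almost every $t$.
The last assertion follows from Fubini's theorem.
\end{proof}

\begin{thebibliography}{LTWW02}
\bibitem[AB02]{AB02} A.~Avila and J.~Bochi, A formula with some applications to the theory of Lyapunov exponents, {\em Israel J. Math.} 131 (2002).
\bibitem[ADZ14]{ADZ14} A.~Avila, D.~Damanik and Z.~Zhang, Singular density of states measure for subshift and quasi-periodic Schr\"odinger operators, {\em Comm. Math. Phys.} 330 (2014).
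\bibitem[AR09]{AR09} A.~Avila and T.~Roblin, Uniform exponential growth for some $\mathrm{SL}(2,\R)$ matrix products, {\em J. Mod. Dyn.} 3 (2009).
\bibitem[BIST89]{BIST89} J.~Bellissard, B.~Iochum, E.~Scoppola and D.~Testard, Spectral properties of one-dimensional quasi-crystals, {\em Comm. Math. Phys.} 125 (1989).
\bibitem[BF06]{BF06} J.~Bochi and B.~Fayad, Dichotomies between uniform hyperbolicity and zero Lyapunov exponents for $\mathrm{SL}(2,\R)$ cocycles, {\em Bull. Braz. Math. Soc.} 37 (2006).
\bibitem[BM15]{BM15} J.~Bochi and I.~D.~Morris, Continuity properties of the lower spectral radius, {\em Proc. Lond. Math. Soc.} 110 (2015).
\bibitem[Bo85]{Bo85} M.~Boshernitzan, A unique ergodicity of minimal symbolic flows with linear block growth, {\em J. Analyse Math.} 44 (1984/85).
\bibitem[CDFG22]{CDFG22} J.~Chaika, D.~Damanik, J.~Fillman and P.~Gohlke, Zero measure spectrum for multi-frequency Schr\"odinger operators, {\em J. Spectr. Theory} 12 (2022).
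\bibitem[DFLY16]{DFLY16} D.~Damanik, J.~Fillman, M.~Lukic and W.~Yessen, Characterizations of uniform hyperbolicity and spectra of CMV matrices, {\em Discrete Contin. Dyn. Syst. Ser. S} 9 (2016).
\bibitem[DL06]{DL06} D.~Damanik and D.~Lenz, A condition of Boshernitzan and uniform convergence in the multiplicative ergodic theorem, {\em Duke Math. J.} 133 (2006).
\bibitem[DDMP21]{DDMP21} S.~Donoso, F.~Durand, A.~Maass and S.~Petite, Interplay between finite topological rank minimal Cantor systems, $\cS$-adic subshifts and their complexity, {\em Trans. Amer. Math. Soc.} 374 (2021).
\bibitem[Es23]{Es23} B.~Espinoza, The structure of low complexity subshifts, arXiv preprint (2023).
\bibitem[FK08]{FK08} B.~Fayad and R.~Krikorian, Exponential growth of product of matrices in $\mathrm{SL}(2,\R)$, {\em Nonlinearity} 21 (2008).
\bibitem[He83]{He83} M.~Herman, Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2, {\em Comment. Math. Helv.} 58 (1983).
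\bibitem[Jo86]{Jo86} R.~Johnson, Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients, {\em J. Differential Equations} 61 (1986).
\bibitem[Ko89]{Ko89} S.~Kotani, Jacobi matrices with random potentials taking finitely many values, {\em Rev. Math. Phys.} 1 (1989).
\bibitem[Le02]{Le02} D.~Lenz, Singular spectrum of Lebesgue measure zero for one-dimensional quasicrystals, {\em Comm. Math. Phys.} 227 (2002).
\bibitem[LTWW02]{LTWW02} Q.-H.~Liu, B.~Tan, Z.-X.~Wen and J.~Wu, Measure zero spectrum of a class of Schr\"odinger operators, {\em J. Statist. Phys.} 106 (2002).
\bibitem[PS10]{PS10} Y.~Peres and W.~Schlag, Two Erd\H{o}s problems on lacunary sequences: chromatic number and Diophantine approximation, {\em Bull. Lond. Math. Soc.} 42 (2010).
\bibitem[Si05]{Si05} B.~Simon, {\em Orthogonal Polynomials on the Unit Circle, Part 2: Spectral Theory}, Amer. Math. Soc., 2005.
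\bibitem[Su89]{Su89} A.~S\"ut\H{o}, Singular continuous spectrum on a Cantor set of zero Lebesgue measure for the Fibonacci Hamiltonian, {\em J. Statist. Phys.} 56 (1989).
\bibitem[Zh20]{Zh20} Z.~Zhang, Uniform hyperbolicity and its relation with spectral analysis of 1D discrete Schr\"odinger operators, {\em J. Spectr. Theory} 10 (2020).
\end{thebibliography}

\end{document}
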